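\documentclass{article}

\usepackage{amsmath, amssymb}
\usepackage{amsthm}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\rmx}{{\rho_{M}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\I}{{\mathcal{I}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\NN}{{\mathcal{N}}}
\newcommand{\cone}{{\mathcal{C}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\numberwithin{equation}{section}

\title{The sharp range of blow up rates for co-rotational wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finite energy co-rotational wave maps from $\R^{2+1}$ into a smooth sphere of revolution are considered, which blow up at $t=0$ by concentrating a harmonic map $Q(\lambda(t)r)$. It is proven that every such rate satisfies $\int_0t^{-3}\lambda(t)^{-2}\,dt<\infty$. Conversely, every $\lambda$ with this property occurs, under a monotonicity and Lipschitz hypothesis which holds for all logarithmico-exponential functions and cannot be omitted. For example, $t^{-1}|\log t|^\beta$ is a blow up rate if and only if $\beta>1/2$. It is also shown that $C^\infty$ data can blow up arbitrarily fast. The solutions are obtained by prescribing $\partial_ru(t,0)=\lambda(t)$ and using $r$ as the evolution variable.
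\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{wm}
-u_{tt}+u_{rr}+\frac{1}{r}u_r=\frac{f(u)}{r^2},\qquad f=gg',
\end{equation}
of co-rotational wave maps from $\R^{2+1}$ into a surface of revolution with metric $d\rho^2+g(\rho)^2d\theta^2$. Singularities will be placed at $t=r=0$ and approached from $t>0$. Shatah and Tahvildar-Zadeh \cite{ST} showed that no energy concentrates at the scale $r\sim t$, and Struwe \cite{S} showed that a harmonic map bubbles off at a smaller scale. For the round sphere the full decomposition into bubbles is now known \cite{DKMM,JL}. In the case of one bubble $Q$, the solution inside the light cone $r<t$ is
\begin{equation}\label{form}
u(t,r)=Q(\lambda(t)r)+\epsilon(t,r),\qquad t\lambda(t)\to\infty,
\end{equation}
with $\epsilon$ small in the energy norm. The question studied here is which functions $\lambda$ occur.

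For the round sphere, Krieger, Schlag, and T\u ataru \cite{KST} obtained $\lambda=t^{-1-\nu}$ with $\nu>1/2$. C\^arstea \cite{C} extended this to surfaces of revolution with $g$ entire. The range was enlarged to $\nu>0$ by Gao and Krieger \cite{GK} for the sphere, and by Gao \cite{G} for the surfaces of \cite{C}.

Several other rates are known for the sphere. Rapha\"el and Rodnianski \cite{RR} found a stable regime with $\lambda\asymp t^{-1}e^{\sqrt{|\log t|}}$, see also \cite{Kim}. Jendrej, Lawrie, and Rodriguez \cite{JLR} obtained $\lambda\asymp t^{-1-\nu}|\log t|$, $\nu>9/2$, by prescribing the radiation. Jeong \cite{J} constructed smooth solutions with the rates $t^{-l}|\log t|^{l/(l-1)}$, $l=2,3,\ldots$, see also \cite{LYZ}. Related results are the rates in infinite time of Pillai \cite{P} and, for the focusing quintic wave equation in $\R^3$, the oscillating rates of \cite{DHKS} and the non-quantized rates of Kadar \cite{K}. To my knowledge, the only general lower bound on $\lambda$ available so far is the one in \eqref{form}, and no solution of \eqref{wm} was known to blow up more slowly than in \cite{RR}, or faster than every power of $1/t$.

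The main result (Theorem \ref{main} below) is that the threshold is
\begin{equation}\label{dini}
\int_0\frac{1}{(t\lambda(t))^2}\,\frac{dt}{t}<\infty .
\end{equation}
This condition is necessary, with no regularity assumed of $\lambda$. It is sufficient whenever $(t\lambda)^{-\gamma}$ is a monotone Lipschitz function of $\log t$ for some $\gamma\in(0,1)$. Many oscillating rates are obtained as well, and rates such as $e^{1/t}$ are realized by $C^\infty$ solutions. The metric is only required to be smooth.

The proof differs from those in \cite{KST,C,GK,G}, which construct approximate solutions to high order and complete them by means of a distorted Fourier transform. Here the value $u_r(t,0)=\lambda(t)$ is prescribed on the half axis $t>0$, and \eqref{wm} is solved in the direction of increasing $r$. The region determined by these data is exactly the interior of the light cone. In this direction the potential created by $Q$ is a perturbation of Volterra type, so no spectral information is needed.

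Section \ref{inside} contains this construction and the proof that the energy is finite. Exchanging $t$ and $r$ is a classical device for one dimensional wave equations, for instance in control theory \cite{Z}. The kernel used for it, which is recalled in Appendix \ref{appendix}, is the Riemann function of the Euler--Poisson--Darboux equation \cite{Co}. Section \ref{regularity} deals with the regularity at the boundary of the cone. Section \ref{lower} proves the necessity of \eqref{dini}. It rests on a quantitative form of the arguments in null coordinates of \cite{CT,ST}, applied to the Bogomol'nyi factorization, whose importance for blow up is known from \cite{RS,RR}. The proofs are completed in section \ref{end}.

\section{Setup}

The notation $A\lesssim B$ means $A\leq CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. The centered Hardy--Littlewood maximal operator in $t$ is denoted by $M$. Functions to which it is applied are extended by zero.

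\subsection{The Manifold}

Let $N$ be a two dimensional sphere with a smooth metric $d\rho^2+g(\rho)^2d\theta^2$, $0\leq\rho\leq\rmx$. This means that:
\begin{itemize}
\item[i)] $g\in C^\infty(\R)$ is odd with respect to $0$ and with respect to $\rmx$;
\item[ii)] $g>0$ on $(0,\rmx)$, $g'(0)=1$, and $g'(\rmx)=-1$.
\end{itemize}
Neither analyticity nor the bound $|g'|<1$ of \cite{C} is assumed. The function $g$ is periodic, so all its derivatives are bounded. Its zeros are the multiples of $\rmx$, and there $g'=\pm1$, $g''=0$. It follows that $(f'-1)/g^2$ and $f''/g$ are smooth and periodic.

\subsection{The Equation}

A \emph{finite energy solution} on $(0,t_0]$ is a continuous function $u(t,r)$ which solves \eqref{wm} for $r>0$ in the sense of distributions, for which $u_t$, $u_r$, $g(u)/r$ are continuous in $t$ with values in $L^2(r\,dr)$, and whose energy
\begin{equation}
\E(u)=\frac12\int_0^\infty\left[u_t^2+u_r^2+\frac{g(u)^2}{r^2}\right]r\,dr
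\end{equation}
is constant. Remainders will be measured by
\begin{equation}
\E_{loc}(\epsilon)(t)=\int_0^t\left[\epsilon_t^2+\epsilon_r^2+\frac{\epsilon^2}{r^2}\right]r\,dr.
\end{equation}
A solution is called smooth at $r=0$ if its odd extension in $r$ is smooth.

For $w=u-\rmx$ the equation reads
\begin{equation}\label{oned}
(\partial_t^2-\partial_r^2)(r^{1/2}w)=r^{-3/2}\widetilde f(w),\qquad\widetilde f(w)=\frac w4-f(\rmx+w).
\end{equation}
Away from $r=0$ this is a one dimensional wave equation with a smooth, globally Lipschitz nonlinearity. The standard theory of such equations will be used freely: with either $t$ or $r$ as the evolution variable, data in $H^{1+\sigma}\times H^\sigma$, $\sigma\geq0$, give a unique solution of the same regularity on their whole domain of determinacy, and the local energy identity holds.

\subsection{The Harmonic Map}

The function
\begin{equation}
\Psi(\rho)=\rho\exp\int_0^\rho\left(\frac1{g(\tau)}-\frac1\tau\right)d\tau
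\end{equation}
is an odd diffeomorphism from $(-\rmx,\rmx)$ to $\R$. It satisfies $\Psi'/\Psi=1/g$, and $\Psi\asymp(\rmx-\rho)^{-1}$ near $\rmx$. Let $Q=\Psi^{-1}$. Then
\begin{equation}
RQ'(R)=g(Q(R)),\qquad Q'(0)=1,
\end{equation}
and $Q$ is a stationary solution of \eqref{wm}. Another normalization of $Q$ would only multiply $\lambda$ by a constant. Put $\Gamma(R)=R/(1+R^2)$.

\begin{lem}\label{lemma-Q}
For $R\geq0$:
\begin{itemize}
\item[i)] $\rmx-Q\asymp(1+R)^{-1}$, $g(Q)\asymp\Gamma$, and $|1+g'(Q)|\lesssim(1+R^2)^{-1}$;
\item[ii)] if $h/g^m$ is smooth, then $|(R\partial_R)^jh(Q)|\lesssim\Gamma^m$ for each $j\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
Part i) follows from the behavior of $\Psi$ and from $g''(\rmx)=0$. On functions of $Q$ the operator $R\partial_R$ acts as $g\partial_\rho$, which preserves divisibility by $g^m$. This gives ii).
\end{proof}

\subsection{The Theorems}

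\begin{dfn}
A positive continuous function $\lambda$, defined for small $t>0$, is a \emph{blow up rate} if $t\lambda(t)\to\infty$ as $t\to0$, and there is a finite energy solution $u$ such that $\epsilon=u-Q(\lambda(t)r)$ satisfies
\begin{equation}\label{rate}
\lim_{t\to0}\int_0^t\left[u_t^2+\epsilon_r^2+\frac{\epsilon^2}{r^2}\right]r\,dr=0.
\end{equation}
\end{dfn}

Note that \eqref{rate} implies $\sup_{r\leq t}|\epsilon|\to0$, and that it is not affected if $\lambda$ is multiplied by $1+o(1)$.

\begin{thm}\label{main}
\begin{itemize}
\item[i)] Every blow up rate satisfies \eqref{dini}.
\item[ii)] Suppose that, for some $\gamma\in(0,1)$, $(t\lambda(t))^{-\gamma}$ is a monotone Lipschitz function of $\log t$ for small $t$. Then $\lambda$ is a blow up rate if and only if \eqref{dini} holds.
\item[iii)] Statement ii) becomes false if monotonicity is omitted, and also if $\gamma=1$ is allowed.
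\end{itemize}
\end{thm}

Part i) is a case of the following result, in which any number of bubbles may be present.

\begin{thm}\label{thm-lower}
Let $u$ be a finite energy solution on $(0,t_0]$. Then $\rho_*=\lim_{t\to0}u(t,t)$ exists and is a zero of $g$. For $\delta>0$ let
\begin{equation}
r_\delta(t)=\sup\{r\in(0,t]:|u(t,r)-\rho_*|\geq\delta\},\qquad\sup\emptyset=0.
\end{equation}
Then $\int_0^{t_0}r_\delta(t)^2\,t^{-3}\,dt<\infty$.
\end{thm}

The construction itself requires no monotonicity. For a smooth positive $\lambda$ let $\mu=1/\lambda$ and
\begin{equation}
F(t)=\frac{\mu}{t^2}+\frac{(\mu')^2}{\mu}+|\mu''|\log\left(2+\frac t\mu\right).
\end{equation}
With $I_j=(2^j,2^{j+1})$ and $1<p\leq2$, define
\begin{equation}
\I(T)=\sum_{j\in\Z}\left(\int_{I_j\cap(0,T)}(tF(t))^p\,\frac{dt}{t}\right)^{2/p}.
\end{equation}
For $p=2$ this is $\int_0^TtF^2\,dt$.

\begin{thm}\label{thm-construction}
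Let $\lambda$ be smooth and positive, and suppose that $\I(T)<\infty$ for some $T>0$ and some $p\in(1,2]$. Then $\lambda$ is a blow up rate. More precisely, for small $t_0$ there is a finite energy solution on $(0,t_0]$ which is smooth for $0\leq r<t$, equals $\rmx$ for $r\geq3t_0$, and satisfies \eqref{rate} together with
\begin{equation}
u(t,0)=0,\qquad u_r(t,0)=\lambda(t),\qquad\E_{loc}(\epsilon)(t)\lesssim\I(2t).
\end{equation}
\end{thm}

\begin{thm}\label{thm-regularity}
Let $\lambda$ be smooth, with $\lambda\gtrsim t^{-1-\nu}$ for some $\nu>0$, and suppose that
\begin{equation}\label{symbol}
|t^k\lambda^{(k)}(t)|\leq C_{k,\delta}\,\lambda(t)\,(t\lambda(t))^\delta\qquad\text{for all }k\geq1,\ \delta>0.
\end{equation}
Then Theorem \ref{thm-construction} applies. The solution can be chosen so that, for every $\sigma\in(0,\nu)$, it is locally of class $C^{\sigma+1/2}$ on $\{0\leq r\leq t,\ 0<t\leq t_0\}$, and the corresponding wave map is of class $H^{1+\sigma}\times H^\sigma$ on $\R^2$ for $0<t\leq t_0$. If $\lambda\gtrsim t^{-1-\nu}$ for every $\nu$, the solution can be chosen $C^\infty$ on $(0,t_0]\times\R^2$.
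\end{thm}

\begin{cor}\label{corollary}
\begin{itemize}
\item[i)] A positive logarithmico-exponential function, in the sense of Hardy, is a blow up rate if and only if it satisfies \eqref{dini}. In particular, $t^{-1}|\log t|^\beta$ is a blow up rate if and only if $\beta>1/2$.
\item[ii)] Let $\Lambda>0$ be any function such that $t\Lambda(t)$ is monotone. There is a blow up rate $\lambda\leq\Lambda$ if and only if $\Lambda$ satisfies \eqref{dini}.
\item[iii)] For every positive continuous $\Lambda$ on $(0,1]$ there is a solution with $C^\infty$ data, constant outside a compact set, which blows up with a rate $\lambda\geq\Lambda$.
\end{itemize}
\end{cor}

For $\lambda=t^{-1-\nu}$ one finds $\I(2t)\asymp(t\lambda)^{-2}|\log t|^2$. Thus Theorems \ref{thm-construction} and \ref{thm-regularity} contain the main theorem of \cite{C}, for all $\nu>0$ and all smooth $g$. The present $\epsilon$ is the term called $u^e$ there, and no further term is needed. Both theorems also apply to $e^{1/t}$, and to $t^{-3-\sin\log t}$, which is not monotone and has no limiting exponent.

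For any smooth $\lambda$ with $|t\lambda'|+|t^2\lambda''|\lesssim\lambda$, the hypothesis of Theorem \ref{thm-construction} holds if the integral in \eqref{dini} converges with an extra factor $\log^2(2+t\lambda)$. A necessary and sufficient condition for all oscillating rates is not claimed here, nor is a classification of the rates of $C^\infty$ solutions.

\section{The Solution Inside the Cone}\label{inside}

Let
\begin{gather}
\cone_T=\{(t,r):0\leq r<t,\ t+r<T\},\\
\Delta(t,r)=\{(t',r'):r'\geq0,\ |t'-t|+r'\leq r\}.
\end{gather}
The triangles $\Delta(T/2,\tau)$, $\tau<T/2$, exhaust $\cone_T$. Equation \eqref{wm} can be written as
\begin{equation}
Lu=\frac{f(u)-u}{r^2},\qquad L=-\partial_t^2+\partial_r^2+\frac1r\partial_r-\frac1{r^2}.
\end{equation}
By Lemma \ref{lemma-kernel}, if $S$ is smooth and odd in $r$, then the only smooth odd solution of $Lw=S$ with $w=O(r^3)$ is
\begin{equation}\label{green}
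\G S(t,r)=r^2\iint_{\Delta(0,1)}\K(\alpha,\beta)\,S(t+r\alpha,r\beta)\,d\alpha\,d\beta,
\end{equation}
where $0\leq\K\leq\frac12\sqrt{1-|\alpha|}$. If $r<t$ and $t'=t+r\alpha$, then $1-|\alpha|\leq t'/t$. Hence for such $w$ and $(t,r)\in\cone_T$
\begin{equation}\label{basic}
t^m|w(t,r)|\leq\iint_{\Delta(t,r)}(t')^m|Lw(t',r')|\,dt'dr',\qquad m=0,\ \tfrac12 .
\end{equation}

\subsection{Data on the Axis}

\begin{pp}\label{existence}
For every $\lambda\in C^\infty(0,T)$ there is a unique smooth solution of \eqref{wm} on $\cone_T$ with $u(t,0)=0$ and $u_r(t,0)=\lambda(t)$.
\end{pp}

\begin{proof}
Write $u=r(\lambda(t)+v)$, with $v$ even in $r$ and $v(t,0)=0$. The equation becomes $L(rv)=r\Phi(t,r,v)$, where $\Phi=\lambda''+r^{-3}(f(u)-u)$. Since $f(u)-u$ is $u^3$ times a smooth even function, $\Phi$ is smooth in $(t,r,v)$ and even in $r$. The problem is equivalent to
\begin{equation}\label{integral}
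v(t,r)=r^2\iint_{\Delta(0,1)}\beta\,\K(\alpha,\beta)\,\Phi(\cdot,\cdot,v)(t+r\alpha,r\beta)\,d\alpha\,d\beta .
\end{equation}
Fix $\tau<T/2$ and consider the set $|t-T/2|+|r|\leq\tau$, $|r|\leq r_0$. For small $r_0$ the right hand side of \eqref{integral} is a contraction on the unit ball of the continuous even functions on this set.

The iterates $v_n$, with $v_0=0$, are smooth. Let $d_{n,k}$ be the largest of the supremum norms of the partial derivatives of order $k$ of $v_n$. Because $|\alpha|+\beta\leq1$,
\begin{equation}
d_{n+1,k}\leq r_0^2\sup|\Phi_v|\,d_{n,k}+C_k,
\end{equation}
where $C_k$ depends only on bounds for derivatives of lower order. For small $r_0$ the coefficient of $d_{n,k}$ is at most $1/2$, for all $k$ at once. By induction on $k$ all derivatives are bounded uniformly in $n$, so the limit is smooth.

The solution is continued to the rest of $\Delta(T/2,\tau)$ by solving \eqref{oned} with $r$ as the evolution variable. Uniqueness follows from \eqref{integral} and Gronwall's inequality in $r$. Therefore the solutions for different $\tau$ agree.
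\end{proof}

For the rest of this section $\lambda$ is as in Theorem \ref{thm-construction} and $u$ is given by Proposition \ref{existence}. Put
\begin{equation}
R=r/\mu(t),\qquad\Gamma=\Gamma(R),\qquad u_0=Q(R),\qquad\epsilon=u-u_0.
\end{equation}
Then $\epsilon$ is smooth, odd, $O(r^3)$ at the axis, and
\begin{equation}\label{eq-epsilon}
L\epsilon=\partial_t^2u_0+\frac{\NN}{r^2},\qquad\NN=f(u_0+\epsilon)-f(u_0)-\epsilon .
\end{equation}
Since $|f'-1|\lesssim g^2$, there is a constant $C_0$ such that
\begin{equation}\label{W}
\frac{|f'(u)-1|}{r^2}\leq W,\qquad\frac{|\NN|}{r^2}\leq W|\epsilon|,\qquad\text{where }W=C_0\frac{\Gamma^2+\epsilon^2}{r^2}.
\end{equation}

\subsection{A Space of Functions}

Let $\kappa=1-1/p$, and let $X$ be the space of functions on $(0,\infty)$ with the norm
\begin{equation}
\|G\|_X^2=\sum_{j\in\Z}G_j^2,\qquad G_j=2^{j(1/2-1/p)}\|G\|_{L^p(I_j)}.
\end{equation}
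Then $\|t^{1/2}F\,1_{(0,T)}\|_X^2\asymp\I(T)$. For $p=2$ the space $X$ is $L^2$.

\begin{lem}\label{lemma-X}
For $G\geq0$:
\begin{itemize}
\item[i)] $\|MG\|_X\lesssim\|G\|_X$;
\item[ii)] $t^{-1/2}\int_{t-r}^{t+r}G\lesssim(r/t)^\kappa\|G\|_X$ for $0<r\leq t$;
\item[iii)] $JG(x)=\int_{x/2}^\infty|\tau-x|^{-1/2}\tau^{-1/2}G(\tau)\,d\tau$ satisfies $\|JG\|_{L^2(0,\infty)}\lesssim\|G\|_X$.
\end{itemize}
\end{lem}

\begin{proof}
H\"older's inequality gives ii) for $r\leq t/2$. It also gives $\int_{I_k}G\leq2^{k/2}G_k$, and summing this in $k$ gives ii) for $r>t/2$.

Let $x\in I_j$. If $|k-j|\geq2$, the part of $G$ on $I_k$ contributes at most $C2^{-j/2}2^{-|j-k|/2}G_k$ to $MG(x)$ and to $JG(x)$. For $|k-j|\leq1$ use the boundedness of $M$ on $L^p$, respectively Young's inequality. The latter applies because $|\tau|^{-1/2}\in L^q_{loc}$ for $1/q=3/2-1/p$. Altogether
\begin{equation}
(MG)_j+\|JG\|_{L^2(I_j)}\lesssim\sum_k2^{-|j-k|/2}G_k,
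\end{equation}
which implies i) and iii).
\end{proof}

\subsection{Two Lemmas}

The first lemma concerns the source term in \eqref{eq-epsilon}.

\begin{lem}\label{lemma-source}
For $r\leq t$,
\begin{equation}\label{source}
r|\partial_t^2u_0(t,r)|+\int_0^t|\partial_t^2u_0(t,r')|\,dr'\lesssim F(t).
\end{equation}
Moreover, $\mu/t$, $\mu'$, and $\int_0^t(\partial_tu_0)^2r\,dr$ tend to zero as $t\to0$.
\end{lem}

\begin{proof}
By direct computation,
\begin{equation}
\partial_tu_0=-\frac{\mu'}{\mu}g(Q),\qquad\partial_t^2u_0=-\frac{\mu''}{\mu}g(Q)+\frac{(\mu')^2}{\mu^2}g(Q)(1+g'(Q)).
\end{equation}
Lemma \ref{lemma-Q} gives \eqref{source}. It also gives $\int_0^t(\partial_tu_0)^2r\,dr\lesssim y^2$, where $y=\mu'\log^{1/2}(2+t/\mu)$.

By H\"older's inequality $\int_{t/2}^tF\lesssim\I(t)^{1/2}=o(1)$. Hence there is a point $t'\in[t/2,t]$ with $t'F(t')=o(1)$. At this point $\mu/t'=o(1)$ and
\begin{equation}
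y^2\leq t'F(t')\,\frac{\mu}{t'}\log\left(2+\frac{t'}\mu\right)=o(1).
\end{equation}
Since $|\mu'|/t\leq F$, the derivatives of $\mu/t$ and of $y$ are $O(F)$. So both functions are $o(1)$ on all of $[t/2,t]$. Finally, $|\mu'|\lesssim|y|$.
\end{proof}

The second lemma deals with the potential $W$, which is not small. For functions $Z,S\geq0$ on a triangle $\Delta\subset\cone_T$ put
\begin{equation}
Z^*(t)=\sup_r\frac{Z(t,r)}{r},\qquad\overline S(t)=\int S(t,r)\,dr,
\end{equation}
where $r>0$ ranges over the section of $\Delta$ at time $t$.

\begin{lem}\label{lemma-key}
There are constants $\eta,C>0$, depending only on $g$ and $p$, with the following property. Suppose that on the triangle $\Delta\subset\cone_T$
\begin{equation}\label{boot}
|\mu'|\leq\eta,\qquad|\epsilon|\leq\eta\,(r/t)^\kappa.
\end{equation}
Let $Z,S\geq0$ be continuous on $\Delta$, with $Z=O(r)$ and
\begin{equation}\label{volterra}
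Z(t,r)\leq\iint_{\Delta(t,r)}(WZ+S)\,dt'dr'\qquad\text{for }(t,r)\in\Delta.
\end{equation}
Then $\|Z^*\|_X\leq C\|\overline S\|_X$ and $\|Z^*\|_{L^\infty}\leq C\|\overline S\|_{L^\infty}$.
\end{lem}

\begin{proof}
For a large constant $A$ let $h(R)=\exp(AR^2/(1+R^2))$. Then $1\leq h\leq e^A$ and $Rh'=2A\Gamma^2h$. Take $\eta$ so small that $e^{A\eta^2}\leq2$. With $R'=r'/\mu(t')$, it is claimed that
\begin{equation}\label{h}
h(R')\leq2h(R)\qquad\text{for }(t',r')\in\Delta(t,r).
\end{equation}
Indeed, if $R\leq1/\eta$, then $R\mu(t')\geq r-|t-t'|\geq r'$, so $R'\leq R$. If $R>1/\eta$, then $h(R)\geq e^{A-A\eta^2}\geq e^A/2$.

By \eqref{h} and \eqref{boot}, on each section $t'=\mathrm{const}$ of $\Delta(t,r)$
\begin{equation}
\int r'Wh(R')\,dr'=C_0\int(\Gamma^2+\epsilon^2)h(R')\frac{dr'}{r'}\leq C_0\left(\frac1A+\frac{\eta^2}{\kappa}\right)h(R).
\end{equation}
Let $\Omega(t)=\sup_rZ(t,r)/(rh(R))$. Dividing \eqref{volterra} by $rh(R)$ gives
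\begin{equation}
\Omega\leq2C_0\left(\frac1A+\frac{\eta^2}{\kappa}\right)M\Omega+2M\overline S.
\end{equation}
The function $\Omega$ is bounded and compactly supported in $(0,\infty)$, and $M$ is bounded on $X$ and on $L^\infty$. Choosing first $A$ large and then $\eta$ small, the term with $M\Omega$ can be absorbed in either norm. As $Z^*\leq e^A\Omega$, the lemma follows.
\end{proof}

\subsection{The Estimate for $\epsilon$}

\begin{pp}\label{estimate}
If $T$ is small, then \eqref{boot} holds on all of $\cone_T$, and for $t\leq T/2$
\begin{equation}\label{final}
\sup_{r<t}|\epsilon(t,r)|^2+\E_{loc}(\epsilon)(t)\lesssim\I(2t).
\end{equation}
\end{pp}

\begin{proof}
By Lemma \ref{lemma-source}, $|\mu'|\leq\eta$ on $(0,T)$ for small $T$. Suppose that \eqref{boot} holds on $\Delta=\Delta(T/2,\tau)$, as it does for small $\tau$. By \eqref{basic}, \eqref{eq-epsilon}, and \eqref{W}, the functions $Z=t^{1/2}|\epsilon|$ and $S=t^{1/2}|\partial_t^2u_0|$ satisfy \eqref{volterra}. The two lemmas above give
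\begin{equation}\label{Zstar}
\|Z^*\|_X\lesssim\|\overline S\|_X\lesssim\I(T)^{1/2}.
\end{equation}
On each section $\int rW\,dr\lesssim1$. So \eqref{volterra} and Lemma \ref{lemma-X} ii) yield
\begin{equation}\label{pointwise}
|\epsilon(t,r)|\lesssim t^{-1/2}\int_{t-r}^{t+r}(Z^*+\overline S)\,dt'\lesssim\I(T)^{1/2}(r/t)^\kappa .
\end{equation}
The constants do not depend on $\tau$ or $T$. For small $T$ this is the second bound in \eqref{boot} with $\eta/2$ in place of $\eta$. The function $(t/r)^\kappa\epsilon$ is continuous on $\cone_T$, so by continuity in $\tau$ the bounds \eqref{boot} and \eqref{pointwise} hold on $\cone_T$. By monotone convergence \eqref{Zstar} holds with $Z^*$ taken over the sections of $\cone_T$.

Now let $\phi=r^{1/2}\epsilon$ and $G=Z^*+t^{1/2}F\,1_{(0,T)}$. From \eqref{eq-epsilon}, \eqref{W}, and \eqref{source},
\begin{equation}
|\phi_{rr}-\phi_{tt}|=\left|r^{1/2}L\epsilon+\tfrac34r^{-3/2}\epsilon\right|\lesssim r^{-1/2}t^{-1/2}G(t).
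\end{equation}
The gradient of $\phi$ vanishes on the axis. Integrating along characteristics,
\begin{equation}
|(\phi_r\pm\phi_t)(t,r)|\leq\int_0^r|\phi_{rr}-\phi_{tt}|(t\pm(r-r'),r')\,dr'\lesssim JG(t\pm r).
\end{equation}
By Hardy's inequality and Lemma \ref{lemma-X} iii), for $t\leq T/2$,
\begin{equation}
\E_{loc}(\epsilon)(t)\lesssim\int_0^t(\phi_t^2+\phi_r^2)\,dr\lesssim\|G\|_X^2\lesssim\I(T).
\end{equation}
Replacing $T$ by $2t$ here and in \eqref{pointwise} gives \eqref{final}.
\end{proof}

\section{Higher Regularity}\label{regularity}

In this section $\lambda$ is as in Theorem \ref{thm-regularity}. Let $b=\mu/t\lesssim t^\nu$, and let $\delta>0$ denote an arbitrarily small number. By \eqref{symbol},
\begin{equation}\label{loglambda}
|t^j\partial_t^j\log\lambda|\lesssim b^{-\delta},\qquad j\geq1.
\end{equation}
Hence $tF\lesssim b^{1-\delta}$, and section \ref{inside} applies with $p=2$. Fix $\sigma\in(0,\nu)$ such that $q=\sigma+1/2$ is not an integer. Then $\I(t)\lesssim t^{2\sigma}$. Let $T$ be as in Proposition \ref{estimate}, and let $w=u-\rmx$. All points below lie in $\cone_T$.

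\subsection{Step 1: The Region $r\leq t/2$}

Let $\epsilon_k=\partial_t^k\epsilon$ and $B(t,r)=\sup_{|t'-t|\leq r}b(t')$. It will be shown by induction on $k$ that, for every $\delta>0$,
\begin{equation}\label{ind1}
|t^k\epsilon_k(t,r)|\lesssim\frac rt\,B(t,r)^{1-\delta},\qquad r\leq t/2.
\end{equation}
Differentiating \eqref{eq-epsilon} and using \eqref{W},
\begin{equation}
|L\epsilon_k|\leq W|\epsilon_k|+S_k,\qquad S_k=|\partial_t^{k+2}u_0|+r^{-2}|\NN_k|.
\end{equation}
Here $\NN_0=0$, and for $k\geq1$ the term $\NN_k=\partial_t^k\NN-(f'(u)-1)\epsilon_k$ contains only the $\epsilon_j$ with $j<k$. Write
\begin{equation}
\NN=(f'(u_0)-1)\epsilon+\tfrac12f''(u_0)\epsilon^2+f_3(u_0,\epsilon)\epsilon^3,
\end{equation}
where $f_3$ and all its derivatives are bounded. Let $E=\sum_{j<k}|t^j\epsilon_j|$. By the induction hypothesis $E\lesssim(r/t)B^{1-\delta}\lesssim1$. Lemma \ref{lemma-Q} ii) and \eqref{loglambda} then give
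\begin{equation}
t^kS_k\lesssim\frac{b^{-\delta}\Gamma}{t^2}+\frac{b^{-\delta}(\Gamma^2E+\Gamma E^2)+E^3}{r^2}.
\end{equation}
Since $\mu'$ is bounded, $B\lesssim(1+R)b$. Using this in the term $\Gamma^2E$,
\begin{equation}\label{Sk}
t^kS_k\lesssim\frac{b^{-\delta}\Gamma}{t^2}+\frac{b^{1-2\delta}(1+R)\Gamma^2}{tr}+\frac{rB^{1-\delta}}{t^3}.
\end{equation}

If $r\leq t/2$ and $(t',r')\in\Delta(t,r)$, then $r'\leq t'/2$, $t'\asymp t$, and $b(t')\leq B(t',r')\leq B(t,r)$. Also
\begin{equation}
\int_0^{t}\Gamma\,dr\lesssim tb\log(2+1/b),\qquad\int_0^\infty(1+R)\Gamma^2\,\frac{dR}{R}<\infty.
\end{equation}
Integrating \eqref{Sk} over the sections of $\Delta(t,r)$ therefore gives
\begin{equation}
\|\overline{S_k}\|_{L^\infty}\lesssim t^{-k-1}B(t,r)^{1-2\delta}.
\end{equation}
Now apply \eqref{basic} with $m=0$, and the $L^\infty$ part of Lemma \ref{lemma-key} with $Z=|\epsilon_k|$ on $\Delta(t,r)$. As $\delta$ is arbitrary, this proves \eqref{ind1}.

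These bounds also show that $\int_0^r(|L\epsilon_k|+|\epsilon_{k+2}|)\,dr'\lesssim t^{\sigma-k-1}$ for $r\leq t/2$. From the identity
\begin{equation}
\partial_r\left(\partial_r\epsilon_k+\frac{\epsilon_k}{r}\right)=L\epsilon_k+\epsilon_{k+2}
\end{equation}
it follows that $|\partial_r\epsilon_k|\lesssim t^{\sigma-k-1}$. On the line $r=t/2$, the derivatives of order $j\geq0$ of $u_0-\rmx$ are $O(t^{-j}b^{1-\delta})$, by Lemma \ref{lemma-Q}. Thus
\begin{equation}\label{line}
|\partial_t^k\partial_r^lw(t,t/2)|\lesssim t^{\sigma-k-l}
\end{equation}
for all $k$ and for $l=0,1$. Since $w_{rr}=w_{tt}-w_r/r+f(\rmx+w)/r^2$ and $f(\rmx)=0$, induction on $l$ gives \eqref{line} for all $l$.

\subsection{Step 2: The Region $t/2\leq r<t$}

Let $x=t-r$, $y=t+r$, and $\phi=r^{1/2}w$. The region is $0<3x\leq y$, and in it $r\asymp y$. Equation \eqref{oned} becomes
\begin{equation}\label{null}
4\,\partial_x\partial_y\phi=r^{-3/2}\widetilde f(w),\qquad\widetilde f(0)=0.
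\end{equation}
It will be shown by induction that
\begin{equation}\label{ind2}
|\partial_x^kw|\lesssim y^{\sigma-k}(y/x)^{(k-q)_+}.
\end{equation}
For $k=0$ this follows from \eqref{final} and Lemma \ref{lemma-Q}. Assume it for all orders less than $k$, and apply $\partial_x^{k-1}$ to \eqref{null}. Because $(i-q)_++(j-q)_+\leq(i+j-q)_+$,
\begin{equation}
|\partial_y\partial_x^k\phi|\lesssim y^{q-k-1}(y/x)^{(k-1-q)_+}.
\end{equation}
Integrate in $y$ from the line $y=3x$, on which $|\partial_x^k\phi|\lesssim x^{q-k}$ by \eqref{line}. If $k<q$, the result is $O(y^{q-k})$. If $k>q$, the total power of $y$ in the integrand is less than $-1$, and the result is $O(x^{q-k})$. In both cases \eqref{ind2} follows by the Leibniz rule.

\subsection{Step 3: The Boundary of the Cone}

Let $y$ range over a compact subset of $(0,T)$. Then for all $k$ and $l$
\begin{equation}\label{conormal}
|\partial_x^k\partial_y^lw|\lesssim x^{-(k-q)_+}.
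\end{equation}
For $l=0$ this is \eqref{ind2}. If it is known with fewer than $l$ derivatives in $y$, then differentiating \eqref{null} bounds $\partial_x^k\partial_y^l\phi$ by $Cx^{-(k-1-q)_+}$ for $k\geq1$. The case $k=0$ follows by integrating in $x$ from $x=y/3$.

By \eqref{conormal}, $u$ is of class $C^q$ up to $r=t$. For fixed $t$, the function $w$ is a polynomial in $x$ plus a remainder whose $k$-th derivative is $O(x^{q-k})$ for every $k$. Cut the remainder smoothly into pieces supported where $x\asymp2^{-j}$. For $s\geq0$ their $H^s$ norms are $O(2^{-j(q+1/2-s)})$, which is summable if $s<1+\sigma$. The same argument applies to $w_t$, with $q-1$ in place of $q$. Since $\sigma$ can be taken arbitrarily close to $\nu$, this proves:

\begin{pp}\label{pp-regularity}
For every $\sigma\in(0,\nu)$ the solution is locally $C^{\sigma+1/2}$ on $\{0\leq r\leq t,\ 0<t<T/2\}$, and $(u,u_t)(t)\in H^{1+\sigma}\times H^\sigma$ on the interval $(t/2,t)$.
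\end{pp}

\section{The Lower Bound}\label{lower}

This section proves Theorem \ref{thm-lower}. Here $u$ is an arbitrary finite energy solution, and constants may depend on $\E(u)$.

\subsection{The First Order System}

For a sign $\iota=\pm1$ let
\begin{equation}
v=u_r+\iota\frac{g(u)}{r},\qquad z_\pm=r^{1/2}(u_t\pm v),\qquad c=\frac12-\iota g'(u).
\end{equation}
Then $\partial_ru_t-\partial_tv=-\iota g'(u)u_t/r$, and by \eqref{wm}, $\partial_rv-u_{tt}=-(1-\iota g'(u))v/r$. Equivalently,
\begin{equation}\label{system}
(\partial_r\mp\partial_t)z_\pm=\frac cr\,z_\mp .
\end{equation}
The integral $\int_0^\infty(z_+^2+z_-^2)\,dr$ is bounded by the energy. By \eqref{system}, $z_\pm$ is absolutely continuous along almost every line $t\pm r=\mathrm{const}$. Integration along these lines defines the traces and justifies the identities below.

First, \eqref{system} gives $\partial_t(z_+^2+z_-^2)=\partial_r(z_+^2-z_-^2)$. Integrating over $r>t$ yields the first of the flux bounds
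\begin{equation}\label{flux}
\int_0^{t_0}z_+(t,t)^2\,dt<\infty,\qquad\int_0^{t_0}g(u(t,t))^2\,\frac{dt}t<\infty.
\end{equation}
The second follows by using the first with both signs $\iota$.

\begin{lem}\label{morawetz}
Let $0<\ell(t)\leq t/2$ have Lipschitz constant at most $1/2$. Suppose that $2|c|\leq m-1/2$ in the region $\ell(t)<r<t$. Then, with $a=r/t$,
\begin{gather}
\int_0^{t_0}\int_{\ell(t)}^ta^m\sqrt{1-a}\,(u_t^2+v^2)\,dr\,dt<\infty,\label{bulk}\\
\int_0^{t_0}\frac{\ell(t)^{m+1}}{t^m}\,(u_t^2+v^2)(t,\ell(t))\,dt<\infty.\label{trace}
\end{gather}
\end{lem}

\begin{proof}
Let $\psi(a)=a^m(1+\sqrt{1-a^2})^{-m}$, so that $a\psi'=m\psi/\sqrt{1-a^2}$. Let
\begin{equation}
D=\sqrt{\frac{1+a}{1-a}}\,z_+^2+\sqrt{\frac{1-a}{1+a}}\,z_-^2\geq2|z_+z_-|.
\end{equation}
By \eqref{system},
\begin{equation}
(\partial_r-\partial_t)(\psi z_+^2)+(\partial_r+\partial_t)(\psi z_-^2)=\frac\psi r\,(mD+4cz_+z_-)\geq\frac{\psi D}{2r}.
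\end{equation}
The integral of the left hand side over $t_1<t<t_0$, $\ell(t)<r<t$ equals
\begin{multline}
\left[\int_{\ell(t)}^t\psi\,(z_-^2-z_+^2)\,dr\right]_{t_1}^{t_0}+2\int_{t_1}^{t_0}z_+(t,t)^2\,dt\\
-\int_{t_1}^{t_0}\psi\left[(1+\ell')z_+^2+(1-\ell')z_-^2\right]\Big|_{r=\ell(t)}\,dt.
\end{multline}
The first two terms are bounded independently of $t_1$. Since $\psi\asymp a^m$ and $z_+^2+z_-^2=2r(u_t^2+v^2)$, letting $t_1\to0$ proves both claims.
\end{proof}

\subsection{The Self-Similar Region}

Comparing $u$ with its averages over $[r,r+d]$, the energy bound gives
\begin{equation}\label{holder}
|u(t,r)-u(t',r')|\lesssim(d/r)^{1/2}\qquad\text{if }|t-t'|,\,|r-r'|\leq d\leq r/2.
\end{equation}
Let $0<a_0\leq1/4$. Apply \eqref{bulk} with $\ell=a_0t$, with $m$ large, and with both signs $\iota$. This shows that
\begin{equation}
\int_0^{t_0}\int_{a_0t}^t\sqrt{1-a}\;g(u)^2\,\frac{dr\,dt}{t^2}<\infty.
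\end{equation}
By \eqref{holder}, a point with $2a_0t\leq r\leq t$ at which $|g(u)|\geq\delta$ has a neighborhood of size comparable to $t$ which contributes a fixed positive amount to this integral. Hence $g(u)\to0$ uniformly in $2a_0t\leq r\leq t$ as $t\to0$. These regions are connected, so there is a zero $\rho_*$ of $g$ such that
\begin{equation}\label{selfsimilar}
\lim_{t\to0}\ \sup_{2a_0t\leq r\leq t}|u(t,r)-\rho_*|=0\qquad\text{for every }a_0.
\end{equation}

From now on let $\iota=g'(\rho_*)$. Choose $\delta_0>0$ such that $|\rho-\rho_*|\leq\delta_0$ implies
\begin{equation}\label{delta0}
|1-\iota g'(\rho)|\leq\tfrac14,\qquad|1-\iota g'(\rho)|\lesssim g(\rho)^2,\qquad|g(\rho)|\geq\tfrac12|\rho-\rho_*|.
\end{equation}
Where $|u-\rho_*|\leq\delta_0$ one has $|c|\leq3/4$, so that $m=2$ is allowed in Lemma \ref{morawetz}.

\subsection{The Scale of Concentration}

It is enough to treat $\delta\leq\delta_0$. By \eqref{selfsimilar}, after decreasing $t_0$ it can be assumed that $t_0\leq1/100$ and $r_\delta(t)\leq t/100$. Define
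\begin{equation}
\ell(t)=\max\left\{t^2,\ \sup_{0<t'\leq t_0}\left(r_\delta(t')-\tfrac12|t-t'|\right)\right\}.
\end{equation}
Then $r_\delta\leq\ell\leq t/100$, the Lipschitz constant of $\ell$ is at most $1/2$, and $|u-\rho_*|\leq\delta$ for $\ell(t)\leq r\leq t$. So \eqref{bulk} holds with $m=2$. Put
\begin{equation}
Y(t)=\sup_{\ell(t)\leq r\leq t}r|g(u(t,r))|.
\end{equation}
By the definition of $v$,
\begin{equation}
\partial_r(rg(u))=\frac{1-\iota g'(u)}{r}\,rg(u)+g'(u)\,rv.
\end{equation}
By \eqref{delta0}, the integral of $|1-\iota g'(u)|/r$ over $(\ell(t),t)$ is bounded by the energy. Gronwall's inequality, started at $r=t$, and the Cauchy--Schwarz inequality give
\begin{align}
Y(t)&\lesssim t|g(u(t,t))|+\int_{\ell(t)}^tr|v|\,dr\nonumber\\
&\lesssim t|g(u(t,t))|+t^{3/2}\left(\int_{\ell(t)}^ta^2\sqrt{1-a}\;v^2\,dr\right)^{1/2}.
\end{align}
By \eqref{flux} and \eqref{bulk}, the function $\widetilde Y=t^{-3/2}Y$ belongs to $L^2(0,t_0)$.

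It remains to compare $\ell$ with $Y$. Suppose that $\ell(t)>t^2$. Since $r_\delta$ is upper semicontinuous, the supremum defining $\ell(t)$ is attained at some $t'$. With $r'=r_\delta(t')$,
\begin{equation}
\ell(t)\leq r'=\ell(t'),\qquad|t-t'|\leq2r'\leq t'/50,\qquad|u(t',r')-\rho_*|\geq\delta .
\end{equation}
Let $c_0>0$ be small, depending on $\delta$ and on the energy, and let $\tau\in[t'-c_0r',t']$. Then $\ell(\tau)\leq(1+c_0)r'\leq\tau$, and by \eqref{holder}
\begin{equation}
\delta/2\leq|u(\tau,(1+c_0)r')-\rho_*|\leq\delta.
\end{equation}
Hence $Y(\tau)\geq\delta r'/4$. These $\tau$ fill a fixed fraction of $[t-3r',t+3r']$ and are comparable to $t$. It follows that for all $t\leq t_0$
\begin{equation}
t^{-3/2}r_\delta(t)\leq t^{-3/2}\ell(t)\lesssim t^{1/2}+M\widetilde Y(t).
\end{equation}
The right hand side is in $L^2(0,t_0)$, which proves Theorem \ref{thm-lower}.

\section{The Conclusion of the Argument}\label{end}

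\subsection{Proof of Theorems \ref{thm-construction} and \ref{thm-regularity}}

Let $T$ be as in Proposition \ref{estimate} and let $t_0<T/2$. That proposition and Lemma \ref{lemma-source} give all the assertions of Theorem \ref{thm-construction} which concern the interior of the cone. It remains to extend the solution.

The data $(u,u_t)(t_0)$ are in $H^1\times L^2$ on $(t_0/2,t_0)$. Extend them to $r\geq t_0$ so that they equal $(\rmx,0)$ for $r\geq2t_0$, using an extension operator which is bounded on all $H^s$, $s\geq0$. Fix $t_1\in(0,t_0)$, and suppose that the solution has been defined for all $r$ down to a time $t'\geq t_1$. Solve \eqref{oned} backwards from the data on $r\geq t_1/4$ at time $t'$. For $t'-t_1/4\leq t\leq t'$ this defines a solution on $r\geq t_1/2$. A point with $r<t$ depends only on the data in $r<t'$, so the new solution agrees with $u$ for $t_1/2\leq r<t$, and the two can be joined.

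Finitely many steps reach $t_1$, which is arbitrary. The resulting solution equals $\rmx$ for $r\geq3t_0$. It is smooth near the axis, so the local energy identity shows that its energy is constant. This proves Theorem \ref{thm-construction}.

Under the hypotheses of Theorem \ref{thm-regularity}, Proposition \ref{pp-regularity} shows that the extended data are locally in $H^{1+\sigma}\times H^\sigma$ for all $\sigma<\nu$. Each step above preserves this regularity. If every $\nu$ is admissible, the data and the solution are smooth. This proves Theorem \ref{thm-regularity}.

\subsection{Proof of Theorem \ref{main}}

In the rest of this section $b=(t\lambda)^{-1}$ is regarded as a function of $s=\log(1/t)$. Condition \eqref{dini} then reads $\int^\infty b^2\,ds<\infty$. Let $\chi$ be a smooth nondecreasing function which equals $0$ on $(-\infty,1/4]$ and $1$ on $[3/4,\infty)$.

\paragraph{Part i).} If $\lambda$ is a blow up rate, then $\rho_*=\rmx$. With $\delta=(\rmx-Q(1))/2$, one has $r_\delta(t)\geq1/\lambda(t)$ for small $t$. So Theorem \ref{thm-lower} gives \eqref{dini}.

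\paragraph{Part ii).} Assume \eqref{dini}. Then $b$ decreases to zero as $s\to\infty$. For large $n$ let $b_n=e^{-\sqrt n}$, and let $s_n$ be the first point at which $b=b_n$. The Lipschitz hypothesis gives
\begin{equation}
d_n=s_{n+1}-s_n\gtrsim b_n^\gamma-b_{n+1}^\gamma\gtrsim n^{-1/2}b_n^\gamma .
\end{equation}
Define a smooth function by
\begin{equation}
\widetilde b(s)=b_n+(b_{n+1}-b_n)\,\chi\left(\frac{s-s_n}{d_n}\right),\qquad s_n\leq s\leq s_{n+1}.
\end{equation}
Since $b_{n+1}/b_n\to1$, also $\widetilde b/b\to1$. It therefore suffices to verify the hypothesis of Theorem \ref{thm-construction} for $\mu=t\widetilde b$. Here $\mu'=\widetilde b-\widetilde b_s$ and $t\mu''=\widetilde b_{ss}-\widetilde b_s$, so
\begin{equation}
tF\lesssim\widetilde b+V,\qquad V=\frac{\widetilde b_s^{\,2}}{\widetilde b}+\left(|\widetilde b_s|+|\widetilde b_{ss}|\right)\log\left(2+1/\widetilde b\right).
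\end{equation}
As $p\leq2$, it follows that $\I(T)\lesssim\int\widetilde b^{\,2}\,ds+\left(\int V^p\,ds\right)^{2/p}$. On $[s_n,s_{n+1}]$ one has $V\lesssim n^{1/2}b_n(d_n^{-1}+d_n^{-2})$, hence
\begin{equation}
\int_{s_n}^{s_{n+1}}V^p\,ds\lesssim n^{p/2}b_n^p\left(d_n^{1-p}+d_n^{1-2p}\right)\lesssim n^3\,b_n^{\,p-\gamma(2p-1)}.
\end{equation}
Because $\gamma<1$, the last exponent is positive for $p$ close to $1$. The sum over $n$ then converges, and $\I(T)<\infty$.

\paragraph{Part iii).} First let
\begin{equation}
b(s)=s^{-2/3}\left(2+\sin(s^{3/2})\right).
\end{equation}
Then \eqref{dini} holds, $b^{3/4}$ is Lipschitz, and $\mu'\to0$. Suppose that a solution with this rate exists. For large $R_0$ and small $t_0$, Lemma \ref{morawetz} applies with $\ell=R_0\mu$, $\iota=-1$, and $m=2$. By \eqref{trace},
\begin{equation}\label{contra}
\int_0^{t_0}t\,b^3\,(u_t^2+v^2)(t,\ell(t))\,dt<\infty .
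\end{equation}
The function $U(t)=u(t,\ell(t))$ tends to $Q(R_0)$. For almost every $R_0$ it is locally absolutely continuous, with
\begin{equation}
\frac d{dt}\log\Psi(U)=\frac{u_t+\ell'v}{g(U)}+\frac{\mu'}{\mu}.
\end{equation}
Let $J_n$ be the time interval on which $|s^{3/2}-n\pi|\leq\pi/2$. Its length is comparable to $ts^{-1/2}$. Across it $\log\mu$ changes by $\pm\log3+o(1)$, while $\log\Psi(U)$ changes by $o(1)$. So $\int_{J_n}(|u_t|+|v|)\,dt\gtrsim1$ along the curve. By the Cauchy--Schwarz inequality, the contribution of $J_n$ to \eqref{contra} is at least a multiple of $b^3s^{1/2}\asymp1/n$. This is a contradiction.

Next let $b(n)=2^{-n}$, let $b$ have slope $-1$ on $[n,n+2^{-n-1}]$, and let it be constant on the rest of $[n,n+1]$. Then $b$ is monotone and Lipschitz, and \eqref{dini} holds. Let $t$ and $t'$ correspond to $s=n$ and $s=n+2^{-n-1}$. Then $|t-t'|\leq\mu(t)$ and $\mu(t')/\mu(t)\to1/2$. If \eqref{rate} held, the bound on $\epsilon$ would make the norm of $u(t)-u(t')$ in $L^2((0,\mu(t)),r\,dr)$ comparable to $\mu(t)$. The bound on $u_t$ would make it $o(\mu(t))$. So this is not a blow up rate either.

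\subsection{Proof of Corollary \ref{corollary}}

The necessity in i) and ii) follows from Theorem \ref{main} i). If $\lambda$ is logarithmico-exponential and satisfies \eqref{dini}, then $b^{1/2}$ is eventually monotone and tends to zero. Its derivative in $s$ has a limit in $[-\infty,\infty]$, which must then be zero. So Theorem \ref{main} ii) applies with $\gamma=1/2$, and this proves i).

For ii), let $b=(t\Lambda)^{-1}$, which is nonincreasing in $s$ by \eqref{dini}. Define $\widetilde b$ by $\widetilde b(s)^{1/2}=\int_{s-1}^sb^{1/2}$. Then $b(s)\leq\widetilde b(s)\leq b(s-1)$, and $\widetilde b^{1/2}$ is monotone and Lipschitz. Hence $(t\widetilde b)^{-1}\leq\Lambda$ is a blow up rate.

For iii), let $y(s)=\sum_{n\geq0}c_n(1-\chi(s-n))$ with summable $c_n>0$. All derivatives of $y$ are bounded, and $0<y(s)\leq\sum_{n>s-1}c_n$. If the $c_n$ decrease fast enough, then $1/y\geq\max(s^2,\log\Lambda)$ for $s\geq0$. Put $\lambda=t^{-1}e^{1/y}$. Then $\lambda\geq\Lambda$, and $\lambda\gtrsim t^{-1-\nu}$ for every $\nu$. The $k$-th derivative of $1/y=\log(t\lambda)$ in $s$ is $O(y^{-k-1})$, so \eqref{symbol} holds. Theorem \ref{thm-regularity} gives the required solution.

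\appendix

\section{An Analysis of the Operator $L$}\label{appendix}

The Legendre function of degree $1/2$ is the solution of
\begin{equation}
(z^2-1)P''+2zP'=\tfrac34P,\qquad P(1)=1,
\end{equation}
which is analytic at $z=1$. For $z\geq1$ it is given by Laplace's integral
\begin{equation}
P(z)=\frac1\pi\int_0^\pi\left(z+\sqrt{z^2-1}\,\cos\omega\right)^{1/2}d\omega .
\end{equation}
By the Cauchy--Schwarz inequality, $0<P(z)\leq z^{1/2}$. For $\beta>0$ and $|\alpha|+\beta\leq1$ define
\begin{equation}
\K(\alpha,\beta)=\frac12\,\beta^{1/2}\,P\left(\frac{1+\beta^2-\alpha^2}{2\beta}\right),
\end{equation}
and let $\G$ be the operator \eqref{green}.

\begin{lem}\label{lemma-kernel}
The kernel satisfies $0\leq\K\leq\frac12\sqrt{1-|\alpha|}$. On any triangle $\Delta(t,r)$:
\begin{itemize}
\item[i)] if $S$ is smooth and odd in $r$, then $\G S$ is smooth, odd, $O(r^3)$, and $L\G S=S$;
\item[ii)] if $w$ is smooth, odd in $r$, and $O(r^3)$, then $w=\G Lw$.
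\end{itemize}
\end{lem}

\begin{proof}
Since $\beta\leq1-|\alpha|$,
\begin{equation}
4\K^2\leq\tfrac12(1+\beta^2-\alpha^2)\leq1-|\alpha|.
\end{equation}
The smoothness, parity, and order of vanishing of $\G S$ can be read off from \eqref{green}. Next,
\begin{equation}\label{conjugate}
r^{1/2}Lw=\left(\partial_r^2-\partial_t^2-\frac3{4r^2}\right)(r^{1/2}w).
\end{equation}
The function $z=(r^2+r'^2-(t-t')^2)/(2rr')$ satisfies
\begin{equation}
z_r^2-z_t^2=\frac{z^2-1}{r^2},\qquad z_{rr}-z_{tt}=\frac{2z}{r^2},
\end{equation}
and it equals $1$ on the characteristics through $(t',r')$. Hence $P(z)$ is the Riemann function of the operator in \eqref{conjugate}. If $S$ vanishes near $r=0$, Riemann's formula shows that the unique solution of $Lw=S$ which vanishes near $r=0$ is
\begin{equation}
w(t,r)=\frac12\iint_{\Delta(t,r)}(r'/r)^{1/2}P(z)\,S(t',r')\,dt'dr'=\G S(t,r).
\end{equation}
This proves i) and ii) for functions which vanish near the axis.

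In general, apply this case to $\chi(r/d)S$ and to $\chi(r/d)w$, with $\chi$ as in section \ref{end}, and let $d\to0$. The kernel $\K$ is bounded, and $[L,\chi(r/d)]w=O(d)$ because $w=O(r^3)$. So both identities pass to the limit, the first one in the sense of distributions in $r>0$.
\end{proof}

\end{document}
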